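\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ha}{\mathbb H}
\newcommand{\de}{\partial}
\newcommand{\So}{\mathcal S}
\newcommand{\Ma}{\mathcal M}
\newcommand{\NC}{\mathcal B_\beta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The endpoint of Brennan's conjecture]{Regular poles, $\beta$-numbers and the endpoint of Brennan's conjecture}
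\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the reciprocal of the derivative of any univalent function in the unit disc is dominated by a family of simple boundary poles with square summable masses. This is a pointwise form of Brennan's conjecture at the critical exponent. We deduce that the critical growth of the inverse square integral means and of Brennan's integral is given exactly by a sum over the $\beta$-points of the function, and we show that only the Koebe function and its rotations maximize this sum. On the way we extend the area theorem to a sharp inequality for the powers of the derivative between $-2$ and $2$.
\end{abstract}

\maketitle

\section{Introduction}

The question of how small the derivative of a univalent function can be has been studied intensively since the paper of J. E. Brennan \cite{B} (see, {\sl e.g.}, \cite{CM} and \cite{Be}). Let $\So$ be the class of univalent functions $f:\D\to\C$ with $f(0)=0$ and $f'(0)=1$, and write $\Omega=f(\D)$ and $\varphi=f^{-1}$. Brennan conjectured that $\int_\Omega|\varphi'|^s\,dA<\infty$ for $4/3<s<4$. The difficulty lies near $s=4$, where the integral diverges for the Koebe function $k(z)=z/(1-z)^2$. The conjecture was recently proved in \cite{O}, together with the estimate
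\[
\int_0^{2\pi}|f'(re^{i\theta})|^{-2}\,d\theta\le C_\varepsilon(1-r)^{-1-\varepsilon},\qquad \varepsilon>0 .
\]
I. Binder, O. Ivrii, I. Prause and S. Smirnov \cite{BIPS} then gave a short proof of a stronger bound for the integral means spectrum. These works identify the critical exponent. Here we describe what happens at that exponent.

A model is provided by semigroups of holomorphic self-maps of $\D$, for which the conjecture was known before (see \cite{B}, \cite{AK}). Following F. Bracci, M. D. Contreras and S. D\'{\i}az-Madrigal \cite{BCD}, call $x\in\de\D$ a {\sl $\beta$-point} of $f$, of {\sl mass} $L_f(x)$, if the non-tangential limit
\[
L_f(x):=\angle\lim_{z\to x}\frac{|f'(z)|}{|x-z|}
\]
is finite. The set of such points is denoted by $\NC(f)$. By a theorem of D. Bertilsson \cite[Theorem 2.1]{Be}, they correspond to the points of $\de\Omega$ with positive Carleson--Makarov $\beta$-number, typically tips of slits. If $f$ is star-like, it is the K\"onigs function of the semigroup generated by $G=-f/f'$, and Herglotz' formula writes $G(z)/z$ as a superposition of simple boundary poles. It is shown in \cite{BCD} that the $\beta$-points of $f$ are then the regular poles of $G$, and that the masses $A(x)=|f(x)|/L_f(x)$ of these poles satisfy $\sum A(x)\le2$.

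No such representation holds for a general univalent function. Our main result says that it survives as an inequality, with $\ell^2$ in place of $\ell^1$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every $f\in\So$ there exist points $x_n\in\de\D$, $w_n\in\de\Omega$ and numbers $c_n\ge0$, with $\sum_n c_n^2\le C$, such that
\[
\frac1{|f'(z)|}\le\sup_n\frac{c_n}{|x_n-z|}\quad(z\in\D),\qquad
|\varphi'(w)|^2\le\sup_n\frac{c_n}{|w_n-w|}\quad(w\in\Omega).
\]
\end{theorem}

Thus every Riemann map is dominated by a square summable family of slit tips. Integrating the square of the first inequality removes the $\varepsilon$ from the estimate above. By the second, the set $\{|\varphi'|>\lambda\}$ is covered by discs of radii $c_n\lambda^{-2}$, which gives Brennan's conjecture for $2\le s<4$. Uniform integral estimates equivalent to the conjecture were already found in \cite[Theorem 3.7]{Be}. The new feature is that a single countable set of boundary points accounts for all scales at once. This leads to exact asymptotics. Let
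\[
\Ma(f):=\sum_{x\in\NC(f)}\frac1{L_f(x)^2}.
\]

\begin{theorem}\label{limit}
For every $f\in\So$ the following limits exist and are equal to $\pi\Ma(f)$:
\begin{enumerate}
\item $\displaystyle\lim_{r\to1}\,(1-r)\int_0^{2\pi}|f'(re^{i\theta})|^{-2}\,d\theta$,
\item $\displaystyle\lim_{\lambda\to\infty}4\lambda^4\area\{w\in\Omega:|\varphi'(w)|>\lambda\}$,
\item $\displaystyle\lim_{s\uparrow4}\,(4-s)\int_\Omega|\varphi'|^s\,dA$.
\end{enumerate}
\end{theorem}

In particular, however irregular $\de\Omega$ may be, the critical rate of growth occurs if and only if some boundary point has positive $\beta$-number. A more precise version of (1) is given in Theorem \ref{measures}. We also find the largest possible value of these limits.

\begin{theorem}\label{sharp}
For every $f\in\So$,
\[
\Ma(f)\le64,\qquad \sum_{x\in\NC(f)}\frac{|f(x)|^2}{L_f(x)^2}\le4 .
\]
In each case equality holds if and only if $f$ is a rotation of the Koebe function. Moreover,
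\[
\lim_{s\uparrow4}\,(4-s)\sup_{f\in\So}\int_\Omega|\varphi'|^s\,dA=64\pi .
\]
\end{theorem}

The second inequality reads $\sum A(x)^2\le4$, and is the form taken in the whole class $\So$ by the inequality of \cite{BCD}. Theorems \ref{limit} and \ref{sharp} together are the analogue, for Brennan's problem, of W. K. Hayman's regularity theorem for the coefficients \cite{Ha}. If $f$ is not a rotation of $k$, its inverse square means and its Brennan integrals are smaller than those of $k$ for all $r$ close to $1$ and all $s$ close to $4$, respectively. Earlier extremal results in this direction concern finitely many Taylor coefficients of negative powers of $f'$ (see \cite{Be1}, \cite{RW}).

The starting point of the proofs is the count of maxima and saddles introduced in \cite{O}, in the form given to it in \cite{BIPS}. We reprove it in Section \ref{s3}, for a weight chosen so that the resulting inequality is sharp (Theorem \ref{area}). We then vary the weight and obtain an $L^2$ estimate for $f'''$ at the critical exponent (Theorem \ref{third}). Perturbing the weight by a function of $f$ is proposed in \cite{BIPS} in order to get strict inequalities at other exponents, and H. Hedenmalm \cite{He} obtains a quantitative surplus in the count by a different argument. In Section \ref{s4} a stopping time argument, in the spirit of those of C. J. Bishop and P. W. Jones \cite{BJ} for the Schwarzian derivative, gives Theorems \ref{main} and \ref{limit}. Theorem \ref{sharp} is proved in Section \ref{s5}.

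\section{Preliminaries}

\subsection{Univalent functions}\label{univ}
The facts recalled in this subsection can be found in \cite{D} or \cite{P}. The letter $C$ denotes absolute constants, which may change from line to line.

Let $f\in\So$. For $\zeta\in\de\D$ and $0<y\le1$ put
\[
\nu(\zeta,y):=-y\zeta\,\frac{f''((1-y)\zeta)}{f'((1-y)\zeta)} .
\]
Bieberbach's inequality $|(1-|z|^2)f''(z)/f'(z)-2\bar z|\le4$ shows that $|\nu|\le4$ and that $(1+r)^3|f'(r\zeta)|/(1-r)$ is non-decreasing in $r$. Hence
\begin{equation}\label{mono}
\frac{y}{|f'((1-y)\zeta)|}\le\frac{8y'}{|f'((1-y')\zeta)|}\le8,\qquad 0<y\le y'\le1 .
\end{equation}
By Koebe's distortion theorem, if $z,z'$ are at bounded hyperbolic distance then $|f'(z')|\le C|f'(z)|$ and $|f(z')-f(z)|\le C(1-|z|)|f'(z)|$. Also, $\dist(f(z),\de\Omega)\le2(1-|z|)|f'(z)|$. Finally, $1/4\le\dist(0,\de\Omega)\le1$, and the value $1/4$ is attained only by the rotations of $k$.

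Let $\Sigma$ be the class of functions $g(z)=z+b_0+b_1z^{-1}+\cdots$ univalent in $|z|>1$. They satisfy
\begin{equation}\label{sigma}
1-|z|^{-2}\le|g'(z)|\le(1-|z|^{-2})^{-1}.
\end{equation}
We call $g$ {\sl smooth} if it extends univalently to a neighborhood of $|z|\ge1$. Every $g\in\Sigma$ is the limit of the smooth functions $g(Rz)/R$ as $R\downarrow1$. On the cylinder $Z:=\{\omega=\theta+iy:y\ge0\}/2\pi\Z$ we set
\[
F(\omega):=g(e^{-i\omega}),\qquad P:=F''/F',\qquad T:=F'''/F'=P'+P^2 .
\]
If $0<y\le2$, then $F$ is univalent in the disc of center $\omega$ and radius $y$. So $|F'|$ varies by a bounded factor in the disc of radius $y/2$, and
\begin{equation}\label{koebe}
y^{n+1}|P^{(n)}(\omega)|\le C,\qquad 0<y\le2,\quad n=0,1,2,3 .
\end{equation}
For real $p$ write $(g')^{-p/2}=1+\sum_{n\ge2}\alpha_nz^{-n}$, and define
\begin{equation}\label{Np}
N_p(y):=\int_0^{2\pi}|F'|^{-p}\,d\theta-2\pi e^{-py}=2\pi e^{-py}\sum_{n\ge2}|\alpha_n|^2e^{-2ny}\ge0 .
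\end{equation}

\subsection{Rescaling and $\beta$-points}
Let $f_n\in\So$, $\zeta_n\in\de\D$ and $y_n\to0$. The univalent functions $\Phi_n$ determined by
\[
\Phi_n(i)=0,\qquad\Phi_n'(v)=\frac{f_n'(\zeta_n(1+iy_nv))}{f_n'(\zeta_n(1-y_n))}
\]
are defined on discs exhausting the upper half-plane $\Ha$. They form a normal family, and each limit $\Phi$ is univalent in $\Ha$. The function $\frac1{2i}\Phi\bigl(i\frac{1+z}{1-z}\bigr)$ belongs to $\So$ and has second coefficient $1+i\Phi''(i)$. By the case of equality in Bieberbach's theorem,
\begin{equation}\label{rigid}
\Re\bigl(i\Phi''(i)\bigr)=1\quad\Longrightarrow\quad\Phi'(v)=v/i\ \text{ on }\Ha .
\end{equation}

The next lemma is part of \cite[Theorem 2.1]{Be}. We include its short proof.

\begin{lemma}\label{bert}
For $f\in\So$ and $x\in\de\D$, the limit $L_f(x)$ exists in $(0,+\infty]$. If it is finite, $f$ has a non-tangential limit $f(x)\in\de\Omega$.
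\end{lemma}

\begin{proof}
The radial limit $L$ exists and is positive by monotonicity. If $L=\infty$, the distortion theorem gives the non-tangential limit. If $L<\infty$, take $f_n=f$ and $\zeta_n=x$. Every limit $\Phi$ satisfies $|\Phi'(iy)|=y$ for $y>0$, so \eqref{rigid} gives $|\Phi'(v)|=|v|$. This means that the non-tangential limit is $L$. Then $f'$ is bounded in each Stolz angle at $x$, and the last assertion follows.
\end{proof}

\begin{lemma}\label{two}
There are absolute constants $\sigma,y_0\in(0,1/2)$ with the following property. If $f\in\So$, $0<y\le y_0$ and $\zeta,\zeta'\in\de\D$ satisfy $|\zeta-\zeta'|=16y$, then $|\nu(\zeta,y)-1|\ge\sigma$ or $|\nu(\zeta',y)-1|\ge\sigma$.
\end{lemma}

\begin{proof}
Otherwise there are $f_n,\zeta_n,\zeta_n'$ and $y_n\to0$ for which both values of $\nu$ tend to $1$. Along a subsequence, $\Phi_n\to\Phi$ and $i\Phi''/\Phi'$ equals $1$ both at $i$ and at one of the points $i\pm16$. This contradicts \eqref{rigid}.
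\end{proof}

\section{Critical points and area theorems}\label{s3}

\subsection{The signed area inequality}
Let $g\in\Sigma$ be smooth. For a function $\eta$ on $Z$ write
\[
[\eta]:=|\eta|+y|\nabla\eta|+y^2|\nabla^2\eta| .
\]
We call a real function $\eta\in C^\infty(Z)$ {\sl admissible} if it vanishes for $y\ge1$ and $[\eta]\le1/10$. For such $\eta$ the weight $\rho:=e^\eta\sinh y$ satisfies $\Delta\log\rho=\Delta\eta-\sinh^{-2}y<0$. Define
\begin{equation}\label{defs}
h:=\frac{\rho}{2\rho_\omega}=\frac{i\tanh y}{1+2i\eta_\omega\tanh y},\qquad
\Gamma:=F-hF',\qquad V:=\frac{|\nabla\rho|}{|F'|}.
\end{equation}
The Jacobian of $\Gamma$ is
\begin{equation}\label{jac}
J=|F'|^2\bigl(|1-h_\omega-hP|^2-|h_{\bar\omega}|^2\bigr).
\end{equation}
In the coordinate $v=1/z=e^{i\omega}$ we have, near $v=0$,
\[
\Gamma=g-zg'+\frac{2\bar v\,g'}{1+|v|^2},\qquad V=\frac{1+|v|^2}{2|g'|}.
\]
Hence $\Gamma$ and $V$ are smooth on the closed disc $|v|\le1$, and the integral in the next lemma converges absolutely. The argument is that of \cite{O} and \cite{BIPS}.

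\begin{lemma}\label{morse}
For every $s>0$ and every admissible $\eta$,
\[
D_s(\eta):=-\int_ZV^sJ\,dA\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\xi\ne b_0$ be a regular value of $\Gamma$ not lying on the curve $F(\{y=0\})$. By Sard's theorem this excludes a set of zero area. Consider
\[
\Lambda_\xi:=\log\frac{\rho}{|F-\xi|}=\eta+\log\frac{1-|v|^2}2-\log|v(g(1/v)-\xi)| .
\]
It is superharmonic in $|v|<1$ and tends to $-\infty$ at the boundary. Since $g$ is univalent, it has at most one pole. The point $v=0$ is not critical, because $\xi\ne b_0$. Elsewhere, away from the pole,
\[
\de_\omega\Lambda_\xi=\frac{\Gamma-\xi}{2h(F-\xi)} .
\]
So the critical points are the finitely many solutions of $\Gamma=\xi$. At each of them $\Lambda_\xi=\log V$, and the Hessian determinant is non-zero and has the sign of $-J$.

Suppose that $\log\lambda$ is not a critical value. By the minimum principle, the components of $\{\Lambda_\xi>\log\lambda\}$ have no holes, so they are smooth Jordan domains. In each of them the indices of $\nabla\Lambda_\xi$ add up to $1$. The pole, if present, has index $1$ and lies in one of the components. Therefore
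\[
-\sum_{\Gamma=\xi,\ V>\lambda}\sgn J\ge0 .
\]
Integrating against $s\lambda^{s-1}d\lambda$ gives $-\sum_{\Gamma=\xi}V^s\sgn J\ge0$. Now integrate in $\xi$ and apply the area formula.
\end{proof}

\subsection{An area theorem for powers of the derivative}
For real $p$ let
\begin{align*}
W_p(y)&:=(2-p+4\sinh^2y)\cosh^py,\\
K_p&:=2\pi p^2\int_0^\infty e^{-(p+2)y}\sinh y\,\cosh^{p-1}y\,dy .
\end{align*}
Note that $W_2(y)=\sinh^22y$ and $K_2=2\pi/3$.

\begin{theorem}\label{area}
Let $-2<p<2$, $p\ne0$. For every $g\in\Sigma$,
\begin{equation}\label{areaineq}
\int_0^\infty W_p(y)N_p(y)\,dy\le K_p ,
\end{equation}
and equality holds for $g(z)=z+1/z$.
\end{theorem}

\begin{proof}
Assume first that $g$ is smooth, and allow also $p=2$. Take $\eta=0$, $s=p+2$ and $U:=|F'|^{-p}$. Then $h=i\tanh y$, and \eqref{jac} gives
\begin{equation}\label{VJ}
V^sJ=aU\bigl(1+2\coth 2y\,\Im P+|P|^2\bigr),\qquad a:=\sinh^2y\,\cosh^py .
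\end{equation}
Let $b:=2a\coth2y$. Since $U_y=pU\Im P$ and $\Delta U=p^2U|P|^2$,
\[
p^2V^sJ=p^2aU+pbU_y+a\Delta U .
\]
Integrate over $Z$ and use \eqref{Np}. The term $2\pi e^{-py}$ contributes what the function $g(z)=z$ does. For that function $P=-i$, and \eqref{VJ} shows that the contribution is $-K_p$. Thus
\[
-p^2D_s(0)=-K_p+\int_0^\infty\bigl(p^2aN_p+pbN_p'+aN_p''\bigr)\,dy .
\]
We integrate by parts. There are no boundary terms: $a,a',b$ vanish at $0$ and are $O(e^{(p+2)y})$ at infinity, where $N_p$ and $N_p'$ are $O(e^{-(p+4)y})$. From $a'-pb=(2-p)\sinh y\cosh^{p+1}y$ we get $p^2a-pb'+a''=W_p$. Therefore
\begin{equation}\label{identity}
p^2D_{p+2}(0)+\int_0^\infty W_pN_p\,dy=K_p .
\end{equation}
Lemma \ref{morse} gives \eqref{areaineq} for smooth $g$, and Fatou's lemma gives it in general.

For $g(z)=z+1/z$ we have $P=\cot\omega$, and the bracket in \eqref{VJ} vanishes identically. Since $p<2$, we have $N_p=O(y^{-\gamma})$ and $N_p'=O(y^{-\gamma-1})$ as $y\to0$, for some $\gamma<1$. The boundary terms again vanish, and the same computation yields equality.
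\end{proof}

\begin{remark}
For $p=-2$, inequality \eqref{areaineq} is the classical area theorem $\sum n|b_n|^2\le1$. For $p=1$ it reads
\[
\sum_{n\ge2}\frac{2n+1}{(n-1)(n+2)}|\alpha_n|^2\le\frac12 .
\]
\end{remark}

\subsection{Varying the weight}
In this subsection $p=2$ and $U=|F'|^{-2}$. We put
\[
u:=\Im P+y|P|^2 .
\]

\begin{lemma}\label{vary}
If $g$ is smooth and $\eta$ is admissible, then
\[
\int_Z\eta\,yu\,U\,dA\le C+C\int_Z[\eta]^2U\,dA .
\]
\end{lemma}

\begin{proof}
For $0\le\varepsilon\le1$ let $\Gamma_\varepsilon=X_1+iX_2$, $V_\varepsilon$ and $J_\varepsilon$ correspond to $\varepsilon\eta$. We regard them as smooth functions of $(\varepsilon,\omega)$ on $[0,1]\times\{0\le y\le1\}$. For $y>0$, $\log V_\varepsilon$ is the value at $\xi=\Gamma_\varepsilon$ of the function
\[
(\varepsilon,\omega,\xi)\mapsto\varepsilon\eta+\log\sinh y-\log|F-\xi| ,
\]
whose gradient in $\omega$ vanishes there. By the chain rule, $d\log V_\varepsilon-\eta\,d\varepsilon$ is a linear combination of $dX_1$ and $dX_2$. Hence
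\[
d\bigl(V_\varepsilon^4\,dX_1\wedge dX_2\bigr)=4\eta V_\varepsilon^4\,d\varepsilon\wedge dX_1\wedge dX_2 .
\]
On the faces $y=0$ and $y=1$ the map $\Gamma_\varepsilon$ does not depend on $\varepsilon$, so $dX_1\wedge dX_2$ restricts to zero. Stokes' theorem and Lemma \ref{morse} give
\begin{equation}\label{stokes}
4\int_0^1\!\!\int_Z\eta V_\varepsilon^4J_\varepsilon\,dA\,d\varepsilon=D_4(0)-D_4(\eta)\le D_4(0).
\end{equation}

Let $y\le1$. By \eqref{defs}, passing from $0$ to $\varepsilon\eta$ changes each of $h/y$, $\nabla h$ and $|\nabla\rho|$ by at most $C[\eta]$. Since $y|P|\le C$, formulas \eqref{jac} and \eqref{VJ} give
\[
|V_\varepsilon^4J_\varepsilon-V_0^4J_0|\le C[\eta]U,\qquad |V_0^4J_0-yuU|\le Cy^2U .
\]
Finally, both terms on the left of \eqref{identity} are non-negative. With $p=2$ this gives $D_4(0)\le C$ and $\int_{y<1}y^2U\,dA\le C$. The lemma now follows from \eqref{stokes}.
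\end{proof}

The two local models for a conformal map at the critical exponent are the half-plane $F(\omega)=\omega$ and the slit $F(\omega)=\omega^2$. Both have $F'''=0$. The next result says that the total deviation from these models is finite.

\begin{theorem}\label{third}
For every $f\in\So$,
\[
\int_\D\frac{|f'''(z)|^2}{|f'(z)|^4}\,(1-|z|)^4\,dA(z)\le C .
\]
\end{theorem}

\begin{proof}
Let $g\in\Sigma$ be smooth. Fix a smooth function $\chi(y)$ with values in $[0,1]$, equal to $1$ for $y\le1/2$ and to $0$ for $y\ge1$. Then
\[
E:=\int_Z\chi y^4|T|^2U\,dA
\]
is finite, and we claim that $E\le C$.

Using $P'=T-P^2$ one checks the identities
\[
T(1+2iy\bar P)=2i(u_\omega+Pu),\qquad|1+2iy\bar P|^2=1+4yu .
\]
Let $m:=\chi y^4(1-2iyP)$. Multiply the first identity by $m\bar TU$ and integrate by parts. Since $\de_\omega\bar T=0$ and $U_\omega=-PU$, we obtain
\[
\int_Z\chi y^4|T|^2(1+4yu)U\,dA=\int_Z2i\,u\,\bar T\,(2mP-m_\omega)\,U\,dA .
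\]
In other words, $E=\int_Z\psi\,yu\,U\,dA$, where
\[
\psi:=\Re\bigl(\Theta\,y^2\bar T\bigr),\qquad\Theta:=2iy^{-3}(2mP-m_\omega)-4\chi y^2T .
\]
The function $\Theta$ is smooth on $Z$ and vanishes for $y\ge1$, and $[\Theta]\le C$ by \eqref{koebe}. So, for $y\le1$,
\[
[\psi]\le C\bigl(y^2|T|+y^3|T'|+y^4|T''|\bigr)\le C .
\]
Apply Cauchy's estimates to $T$ in the disc of center $\omega$ and radius $y/4$, where $U$ varies by a bounded factor, and then Fubini's theorem. This gives
\[
\int_Z[\psi]^2U\,dA\le C\int_{y<5/4}y^4|T|^2U\,dA\le C(E+1),
\]
the part $y\ge1/2$ being bounded by \eqref{sigma} and \eqref{koebe}. For small $\varepsilon>0$ the function $\varepsilon\psi$ is admissible, and Lemma \ref{vary} yields
\[
\varepsilon E\le C+C\varepsilon^2(E+1).
\]
Taking for $\varepsilon$ a small absolute constant proves the claim. By Fatou's lemma,
\begin{equation}\label{Fthird}
\int_{0<y<1/2}y^4\frac{|F'''|^2}{|F'|^4}\,dA\le C\qquad\text{for every }g\in\Sigma .
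\end{equation}

Now let $f\in\So$ and $g(z)=1/f(1/z)$. Then $\Psi(\omega):=f(e^{i\omega})$ equals $1/F(\omega)$, and
\[
\frac{\Psi'''}{\Psi'^2}=-F^2\frac{F'''}{F'^2}+6FP-6F',\qquad
\frac{\Psi'''}{\Psi'^2}=i\,\frac{zf'+3z^2f''+z^3f'''}{z^2f'^2},
\]
where now $z=e^{i\omega}$. For $y<1/2$ the quantities $|F|$, $y|F'|$, $y|P|$, $y/|f'|$ and $y|f''/f'|$ are bounded by $C$. Hence
\[
y^2|f'''/f'^2|\le Cy^2|F'''/F'^2|+C .
\]
So \eqref{Fthird} bounds the integral over $|z|>e^{-1/2}$. The remaining part is bounded because $\So$ is compact.
\end{proof}

\section{The main results}\label{s4}

Throughout this section $f\in\So$ and $q:=1/f'$. The constants $\sigma$ and $y_0$ are those of Lemma \ref{two}, and $\delta:=\sigma/512$.

\subsection{Behavior along a radius}
Where $f'''$ is small, $\nu$ almost solves a Riccati equation with a repelling equilibrium at $1$ (the slit) and an attracting one at $0$ (the half-plane). The next lemma shows that $q$ essentially stops growing once $\nu$ has left the first equilibrium.

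\begin{lemma}\label{radius}
Let $\zeta\in\de\D$ and $0<y<H\le1$, and put $z=(1-y)\zeta$ and $z^*=(1-H)\zeta$. Assume that $|\nu(\zeta,H)-1|\ge\sigma$ and that $(1-|\cdot|)^2|f'''/f'|\le\delta$ on the segment $[z^*,z]$. Then
\begin{align}
|q(z)|&\le C|q(z^*)|+C\int_y^H t\,\bigl|(f'''/f'^2)((1-t)\zeta)\bigr|\,dt,\label{ra}\\
|f(z)-f(z^*)|&\le CH|f'(z^*)| .\label{rb}
\end{align}
\end{lemma}

\begin{proof}
Parametrize the segment as $(1-t)\zeta$ with $t=He^{-\tau}$, and let a dot denote $d/d\tau$. Then
\[
\dot q=\nu q,\qquad\dot\nu=\nu^2-\nu+\epsilon,\qquad\epsilon:=-t^2\zeta^2f'''/f',\quad|\epsilon|\le\delta .
\]
As long as $|\nu|>1/8$, the function $\kappa:=1/\nu-1$ satisfies $|\kappa|\le9$ and $|\dot\kappa-\kappa|=|\epsilon|/|\nu|^2\le\sigma/8$. Initially $|\kappa|\ge\sigma/4$, because $|\nu|\le4$. So $|\kappa|\ge(\sigma/4)e^{\tau/2}$ during this first phase, which therefore lasts for a time at most $2\log(36/\sigma)$. Meanwhile $|q|$ changes by a bounded factor.

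Afterwards $|\nu|\le1/8$, since $\frac{d}{d\tau}|\nu|\le-\frac18+\frac1{64}+\delta<0$ when $|\nu|=1/8$. From $\frac{d}{d\tau}(\nu q)=(2\nu-1)\nu q+\epsilon q$ we get, almost everywhere in this second phase,
\[
\frac{d}{d\tau}\Bigl(|q|+\tfrac43|\nu q|\Bigr)\le\tfrac43|\epsilon q| .
\]
Integration gives \eqref{ra}. On the whole segment we also have $|f'((1-t)\zeta)|\le C|f'(z^*)|(H/t)^{1/8}$, which gives \eqref{rb}.
\end{proof}

\subsection{Domination by boundary poles}

\begin{proof}[Proof of Theorem \ref{main}]
For a half-open dyadic arc $I\subseteq\de\D$ of length $2\pi2^{-n}$, $n\ge0$, let $\ell_I:=2^{-n}$ and
\[
Q_I:=\{(1-y)\zeta:\zeta\in I,\ \ell_I/2<y\le\ell_I\}.
\]
These boxes partition $\D$ and have bounded hyperbolic diameter. Define
\[
\gamma_I:=\ell_I\sup_{Q_I}|q|,\qquad b_I:=\ell_I^3\sup_{Q_I}|f'''/f'^2|,\qquad a_I:=\sum_{I'\supseteq I}\frac{\ell_I}{\ell_{I'}}\,b_{I'} .
\]

{\sl Step 1: square summability.}
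Theorem \ref{third} and the sub-mean value inequality give $\sum b_I^2\le C$. By the Cauchy--Schwarz inequality,
\[
a_I^2\le C\sum_{I'\supseteq I}(\ell_I/\ell_{I'})^{3/2}b_{I'}^2 .
\]
Each $I'$ contains $2^j$ arcs $I$ with $\ell_I/\ell_{I'}=2^{-j}$, so $\sum a_I^2\le C$.

Call $I$ {\sl bad} if $\ell_I>y_0$, or if $(1-|z|)^2|f'''(z)/f'(z)|>\delta$ at some point of $Q_I$. Otherwise call it {\sl good}. The bad arcs of the first kind are bounded in number and have $\gamma_I\le8$. For those of the second kind, the distortion theorem gives $\gamma_I\le Cb_I/\delta$. Thus
\[
\sum_Ia_I^2+\sum_{I\text{ bad}}\gamma_I^2\le C .
\]

{\sl Step 2: the pole attached to a bad arc.}
Let $R$ be a bad arc with $\ell_R/2\le y_0$. For $\zeta\in R$ let $H(\zeta)$ be the largest $y\in(0,\ell_R/2]$ such that $|\nu(\zeta,y)-1|\ge\sigma$, and let $H(\zeta)=0$ if there is none. If $\zeta\ne\zeta'$ belong to $R$, then $y=|\zeta-\zeta'|/16<\ell_R/2$, and Lemma \ref{two} gives
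\[
|\zeta-\zeta'|\le16\max\{H(\zeta),H(\zeta')\}.
\]
Let $H_0:=\inf_RH$, and choose $\zeta_j\in R$ converging to a point $x_R$, with $H(\zeta_j)\to H_0$. Then
\begin{equation}\label{xR}
|\zeta-x_R|\le16H(\zeta),\qquad\zeta\in R .
\end{equation}

By continuity, $|\nu(x_R,y)-1|\le\sigma$ for $H_0<y\le\ell_R/2$. Hence $\Re\nu>0$ there, and $|f'((1-y)x_R)|$ decreases as $y\downarrow H_0$. So $f((1-H_0)x_R)$ is well defined, as a radial limit if $H_0=0$. Let $w_R$ be a point of $\de\Omega$ nearest to it. For $H_0\le y\le\ell_R/2$, $y>0$, the point $f((1-y)x_R)$ is within $y|f'((1-y)x_R)|$ of $f((1-H_0)x_R)$, and within twice that distance of $\de\Omega$. Therefore
\begin{equation}\label{wR}
|f((1-y)x_R)-w_R|\le4y|f'((1-y)x_R)| .
\end{equation}

{\sl Step 3: conclusion.}
For every dyadic arc $I$ choose $x_I'\in I$, and a point $w_I'\in\de\Omega$ nearest to the image of some point of $Q_I$. By the distortion theorem,
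\begin{equation}\label{local}
|q(z)||x_I'-z|+|q(z)|^2|w_I'-f(z)|\le C\ell_I|q(z)|,\qquad z\in Q_I .
\end{equation}
Fix $z=(1-y)\zeta\in Q_I$. If $I$ is bad, the right-hand side is at most $C\gamma_I$.

Suppose $I$ is good, and let $R$ be the smallest bad arc containing it. All dyadic arcs $I'$ with $I\subseteq I'\subsetneq R$ are good, and in particular $\ell_R/2\le y_0$. Put $H:=\max\{y,H(\zeta)\}$ and $z^*:=(1-H)\zeta$. Then \eqref{ra} and \eqref{rb} hold: trivially if $H=y$, and by Lemma \ref{radius} otherwise. The integral in \eqref{ra} is at most $\sum_{I'\supseteq I}b_{I'}/\ell_{I'}=a_I/\ell_I$. Consequently
\[
\ell_I|q(z)|\le Ca_I\qquad\text{or}\qquad|q(z)|\le C|q(z^*)| .
\]

In the first case the right-hand side of \eqref{local} is at most $Ca_I$. Consider the second. By \eqref{xR}, we have $|x_R-z|\le17H$, and the points $z^*$ and $(1-H)x_R$ are at bounded hyperbolic distance. Since $H\ge H_0$, \eqref{rb} and \eqref{wR} give $|w_R-f(z)|\le CH/|q(z^*)|$. Using \eqref{mono} with $y'=\ell_R$, we obtain
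\[
|q(z)||x_R-z|+|q(z)|^2|w_R-f(z)|\le CH|q(z^*)|\le C\gamma_R .
\]

Since $|\varphi'(f(z))|=|q(z)|$, the theorem holds with the following triples $(c_n,x_n,w_n)$: $(Ca_I,x_I',w_I')$ for every $I$; $(C\gamma_I,x_I',w_I')$ for every bad $I$; and $(C\gamma_R,x_R,w_R)$ for every $R$ as in Step 2.
\end{proof}

\begin{remark}
The condition $\sum c_n^2<\infty$ cannot be improved to $\sum c_n^p<\infty$ with $1<p<2$. That would give $\int_0^{2\pi}|f'(re^{i\theta})|^{-p}d\theta=O((1-r)^{1-p})$ for all $f\in\So$, which fails by the examples of L. Carleson and N. Makarov \cite{CM}.
\end{remark}

\subsection{Exact asymptotics}

\begin{theorem}\label{measures}
Let $f\in\So$ and $p\ge2$. As $r\to1$, the measures $(1-r)^{p-1}|f'(re^{i\theta})|^{-p}\,d\theta$ on $\de\D$ converge weakly to the finite, purely atomic measure
\[
\Bigl(\int_\R\frac{dt}{(1+t^2)^{p/2}}\Bigr)\sum_{x\in\NC(f)}\frac{\delta_x}{L_f(x)^p}.
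\]
\end{theorem}

\begin{proof}
Take $x_n=e^{i\theta_n}$ and $c_n$ from Theorem \ref{main}. For the first inequality of that theorem we may assume the $x_n$ distinct, keeping the largest $c_n$ at each point. Since $c_n\to0$, the quantity $\sup_nc_n(1-r)/|x_n-rx|$ tends to $c_j$ if $x=x_j$, and to $0$ if $x$ is none of the $x_n$. Hence
\begin{equation}\label{contain}
\NC(f)\subseteq\{x_n\},\qquad1/L_f(x_n)\le c_n .
\end{equation}

Write $y=1-r$ and fix $N,K\ge1$. For small $y$ the arcs $|\theta-\theta_n|\le Ky$, $n\le N$, are disjoint. By Lemma \ref{bert}, uniformly for $|t|\le K$,
\[
y\,|q(re^{i(\theta_n+ty)})|\to\frac1{L_f(x_n)\sqrt{1+t^2}} .
\]
Off these arcs we use $|q(z)|^p\le\sum_nc_n^p|x_n-z|^{-p}$. It shows that the remaining mass is at most a constant, depending only on $p$, times
\[
K^{1-p}\sum_{n\le N}c_n^p+\sum_{n>N}c_n^p .
\]
Let $y\to0$, and then $K,N\to\infty$.
\end{proof}

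\begin{proof}[Proof of Theorem \ref{limit}]
Statement (1) is the case $p=2$ of Theorem \ref{measures}. For (2), let $\mathcal A(\lambda)$ be the area in question. Then
\[
\lambda^4\mathcal A(\lambda)=\int_{\{|q|>\lambda\}}\lambda^4|q|^{-2}\,dA .
\]
The integrand is at most $\lambda^2$, and the domain of integration is covered by the discs $|z-x_n|<c_n/\lambda$. Those with $n>N$ contribute at most $\pi\sum_{n>N}c_n^2$. The first $N$ are disjoint for large $\lambda$.

In the $n$-th disc substitute $z=x_n(1+iv/\lambda)$, and let $L=L_f(x_n)$. By Lemma \ref{bert}, $|q(z)|/\lambda\to1/(L|v|)$ for each $v\in\Ha$. By \eqref{contain} and bounded convergence, the contribution of this disc tends to
\[
\int_{v\in\Ha,\ |v|<1/L}L^2|v|^2\,dA(v)=\frac{\pi}{4L^2},
\]
understood as $0$ if $L=\infty$. Letting $N\to\infty$ proves (2).

Finally, for $2\le s<4$ the integral of $|\varphi'|^s$ over $\{|\varphi'|\le1\}$ is at most $\int_\Omega|\varphi'|^2dA=\pi$. The integral over $\{|\varphi'|>1\}$ equals $\mathcal A(1)+s\int_1^\infty\lambda^{s-1}\mathcal A(\lambda)\,d\lambda$. So (3) follows from (2).
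\end{proof}

\section{Extremality of the Koebe function}\label{s5}

For $f\in\So$ define
\[
t:=\frac1{4\dist(0,\de\Omega)}\in[1/4,1],\qquad X(z):=\frac{(f(z)/z)^{3/2}}{f'(z)} .
\]
We apply Theorem \ref{area} to the odd function $g(z):=f(z^{-2})^{-1/2}\in\Sigma$, for which $1/g'(z)=X(z^{-2})$. Thus
\begin{equation}\label{NX}
N_p(y)=e^{-py}\int_0^{2\pi}\bigl(|X(e^{-2y}e^{i\theta})|^p-1\bigr)\,d\theta .
\end{equation}
To obtain a sharp constant, we need a sharp {\sl lower} bound for the part of \eqref{areaineq} that lies away from the boundary.

\begin{lemma}\label{bulk}
With the previous notation,
\[
\int_0^\infty\sinh^2(2y)\,N_2(y)\,dy\ge\frac\pi6-\pi(1-\sqrt t\,).
\]
\end{lemma}

\begin{proof}
Let $m(y):=\min_{|z|=e^y}|zg'(z)|$, and write $X(z)=\sum X_nz^n$. By the Cauchy--Schwarz inequality,
\[
\frac{e^{4y}}{m(2y)^2}=\max_{|z|=e^{-4y}}|X(z)|^2\le\frac1{1-e^{-4y}}\sum_{n\ge0}|X_n|^2e^{-4ny}.
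\]
Put $S=\sinh2y$. By \eqref{NX} this says that $N_2(y)+2\pi e^{-2y}\ge4\pi S/m(2y)^2$. The convex function $1/m^2$ lies above its tangent $(3-m/S)/(4S^2)$ at $m=2S$. Since $1-2Se^{-2y}=e^{-4y}$, we obtain
\begin{equation}\label{tangent}
S^2N_2(y)\ge\pi Se^{-4y}+\pi\bigl(2\sinh2y-m(2y)\bigr).
\end{equation}
The first term on the right has integral $\pi/6$ over $(0,\infty)$.

The function $g$ omits a value $w\ne0$ if and only if $w^{-2}\notin\Omega$. So an omitted value $w_0$ of largest modulus has $|w_0|=2\sqrt t$. Follow the ray $\{\lambda w_0:\lambda>1\}$ until it first meets the curve $g(\{|z|=e^Y\})$. The preimage of this segment crosses every circle $|z|=e^y$ with $0<y<Y$, so the segment has length at least $\int_0^Ym(y)\,dy$. As $g$ is odd, $g(z)=z+O(1/z)$. Hence
\[
\int_0^Ym(y)\,dy\le e^Y-2\sqrt t+O(e^{-Y}),
\]
and
\[
\liminf_{Y\to\infty}\int_0^Y\bigl(2\sinh y-m(y)\bigr)\,dy\ge2\sqrt t-2 .
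\]
Integrating \eqref{tangent} over $(0,Y/2)$ and letting $Y\to\infty$ proves the lemma.
\end{proof}

\begin{proposition}\label{Xp}
As $p\uparrow2$, uniformly for $f\in\So$,
\[
(2-p)\int_\D|X|^p\,dA\le\pi(3-2\sqrt t\,)+o(1).
\]
\end{proposition}

\begin{proof}
Let $1\le p<2$ and $B_p:=4\int_0^\infty\sinh^2y\,\cosh^py\,N_p(y)\,dy$. By \eqref{NX},
\[
\int_\D(|X|^p-1)\,dA=2\int_0^\infty e^{(p-4)y}N_p(y)\,dy\le2\int_0^\infty\cosh^py\,N_p(y)\,dy .
\]
So Theorem \ref{area} gives
\[
(2-p)\int_\D(|X|^p-1)\,dA\le2K_p-2B_p .
\]
By \eqref{sigma} and \eqref{Np}, the integrand of $B_p$ is at most $Ce^{-2y}$. For each $y$ it converges as $p\uparrow2$, uniformly in $g$, to $\sinh^2(2y)N_2(y)$. Hence $B_p$ converges uniformly to the integral in Lemma \ref{bulk}. Since $K_p\to2\pi/3$, the right-hand side is at most
\[
\frac{4\pi}3-\frac\pi3+2\pi(1-\sqrt t\,)+o(1)=\pi(3-2\sqrt t\,)+o(1).\qedhere
\]
\end{proof}

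\begin{proof}[Proof of Theorem \ref{sharp}]
At a $\beta$-point $x$, Lemma \ref{bert} gives
\[
\angle\lim_{z\to x}|X(z)||x-z|=|f(x)|^{3/2}/L_f(x).
\]
Take finitely many $\beta$-points, and disjoint truncated Stolz angles of opening $\vartheta<\pi$ at them. As $p\uparrow2$, the integral of $(2-p)|X|^p$ over the angle at $x$ tends to $\vartheta|f(x)|^3/L_f(x)^2$. Applying Proposition \ref{Xp} and letting $\vartheta\to\pi$, we get
\[
\sum_{x\in\NC(f)}\frac{|f(x)|^3}{L_f(x)^2}\le3-2\sqrt t .
\]
Since $f(x)\in\de\Omega$, we have $|f(x)|\ge1/(4t)$. Therefore
\[
\sum_{x\in\NC(f)}\frac{|f(x)|^2}{L_f(x)^2}\le4t(3-2\sqrt t\,),\qquad\Ma(f)\le64t^3(3-2\sqrt t\,).
\]
The function $t(3-2\sqrt t\,)$ is strictly increasing on $[0,1]$ and equals $1$ at $t=1$. This proves both inequalities. Equality forces $t=1$, that is, $f$ is a rotation of $k$. Conversely, $k$ has the single $\beta$-point $-1$, with $L_k(-1)=1/8$ and $k(-1)=-1/4$, so it gives equality in both.

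By the maximum principle, $|z/f(z)|\le4t$ in $\D$. As $4t\ge1$, it follows that $|f'|^{-p}\le(4t)^3|X|^p$ for $0<p<2$. With $s=p+2$, Proposition \ref{Xp} then gives, uniformly in $f$,
\[
(4-s)\int_\Omega|\varphi'|^s\,dA=(2-p)\int_\D|f'|^{-p}\,dA\le64\pi t^3(3-2\sqrt t\,)+o(1),
\]
which is at most $64\pi+o(1)$. Theorem \ref{limit} applied to $k$ shows that the value $64\pi$ is attained in the limit.
\end{proof}

\begin{example}
Let $f\in\So$ map $\D$ onto the plane minus $m$ radial slits with tips $T_1,\dots,T_m$. By \cite[Section 7]{BCD}, the generator $-f/f'$ has $m$ regular poles, of masses $2\mu_j$ with $\mu_j>0$ and $\sum\mu_j=1$. The corresponding $\beta$-points have masses $|T_j|/(2\mu_j)$. So the limits in Theorem \ref{limit} equal $4\pi\sum\mu_j^2/|T_j|^2$. The second inequality of Theorem \ref{sharp} becomes $\sum\mu_j^2\le1$, with equality only for one slit.
\end{example}

\begin{remark}
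Theorem \ref{sharp} establishes the extremality of the Koebe function in the limits $r\to1$ and $s\to4$. We do not know whether $k$ maximizes the inverse square means for each fixed $r$, or Brennan's integral for each fixed $s\in(2,4)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} A. Aleman, A. Kouroupis, {\sl Brennan's conjecture holds for semigroups of holomorphic functions}. arXiv:2409.15074.

\bibitem{Be1} D. Bertilsson, {\sl Coefficient estimates for negative powers of the derivative of univalent functions}. Ark. Mat. 36 (1998), 255--273.

\bibitem{Be} D. Bertilsson, {\sl On Brennan's conjecture in conformal mapping}. PhD Dissertation, Royal Institute of Technology, Stockholm, 1999.

\bibitem{BIPS} I. Binder, O. Ivrii, I. Prause, S. Smirnov, {\sl Brennan's conjecture and the universal integral means spectrum}. arXiv:2610.23853.

\bibitem{BJ} C. J. Bishop, P. W. Jones, {\sl Harmonic measure, $L^2$ estimates and the Schwarzian derivative}. J. Anal. Math. 62 (1994), 77--113.

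\bibitem{BCD} F. Bracci, M. D. Contreras, S. D\'{\i}az-Madrigal, {\sl Regular poles and $\beta$-numbers in the theory of holomorphic semigroups}. arXiv:1201.4705.

\bibitem{B} J. E. Brennan, {\sl The integrability of the derivative in conformal mapping}. J. London Math. Soc. (2) 18 (1978), 261--272.

\bibitem{CM} L. Carleson, N. G. Makarov, {\sl Some results connected with Brennan's conjecture}. Ark. Mat. 32 (1994), 33--62.

\bibitem{D} P. L. Duren, {\sl Univalent Functions}. Springer-Verlag, New York, 1983.

\bibitem{Ha} W. K. Hayman, {\sl The asymptotic behaviour of $p$-valent functions}. Proc. London Math. Soc. (3) 5 (1955), 257--284.

\bibitem{He} H. Hedenmalm, {\sl Geometric folding and maximal asymptotic variance}. arXiv:2611.09697.

\bibitem{O} OpenAI, {\sl Brennan's conjecture and sharp inverse-square integral means}. Preprint, September 24, 2026, \texttt{github.com/openai/math}.

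\bibitem{P} Ch. Pommerenke, {\sl Univalent Functions}. Vandenhoeck \& Ruprecht, G\"ottingen, 1975.

\bibitem{RW} O. Roth, K.-J. Wirths, {\sl A generalization of Bertilsson's theorem}. Bull. Belg. Math. Soc. Simon Stevin 12 (2005), 53--63.

\end{thebibliography}

\end{document}
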